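# The mean-field limit of Gross–Pitaevskii vortices for all vortex numbers $1\ll N\ll 1/\varepsilon$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Serfaty, and then Duerinckx and Serfaty with pinning and forcing, derived incompressible fluid equations from the planar Gross–Pitaevskii equation when the vortex number satisfies $|\log\varepsilon|\ll N\ll1/\varepsilon$. Duerinckx and Serfaty left open whether this holds for all $1\ll N\ll1/\varepsilon$. We prove that it does, with pinning and forcing, and for limit flows with merely bounded vorticity. We also prove a quantitative stability estimate that is uniform over this range.

## 1. Setting and results

Write $\ell=|\log\varepsilon|$, $\langle z,z'\rangle=\operatorname{Re}(z\bar z')$ and $(y_1,y_2)^\perp=(-y_2,y_1)$. We study the conservative model of [DS] on $\mathbb R^2$:

$$i\kappa\,\partial_tu=\Delta u+\frac a{\varepsilon^2}(1-|u|^2)u+\nabla h\cdot\nabla u+i\kappa F^\perp\cdot\nabla u+fu,\qquad a=\exp h,\quad h=\sigma\hat h. \tag{1}$$

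The coefficients are real and independent of time. Our $\kappa$ and $F$ are $\lambda_\varepsilon\ell$ and $\hat F$ in [DS]. The quantities $N,\kappa,\sigma,f$ may depend on $\varepsilon$. For a fixed constant $K$ we assume

$$\begin{gathered}\|\hat h\|_{W^{3,\infty}}+\|\nabla\hat h\|_{H^1}+\|F\|_{H^1\cap W^{2,\infty}}\le K,\qquad\|f\|_{H^1}\le K\kappa^2,\\ 0\le\sigma\le1,\qquad N+\sigma\ell\le K\kappa,\qquad\kappa\le K(N+\ell).\end{gathered}\tag{2}$$

A *solution* on $[0,T]$ is a bounded function $u$ satisfying (1), with $\nabla^2u,\partial_tu\in L^\infty_tL^2$. These norms need not be uniform in $\varepsilon$. For existence see [DS, Proposition 2.2]. The supercurrent is $j=\langle iu,\nabla u\rangle$.

Given a vector field $v$, set

$$m=\operatorname{curl}v,\qquad A=Nv,\qquad D=\nabla-iA,\qquad w=1-|u|^2,\qquad J=\langle iu,Du\rangle,$$

$$P=\frac{aw^2}{4\varepsilon^2},\qquad e=\tfrac12|Du|^2+P,\qquad \mu=\operatorname{curl}(J+A)=2\langle iD_1u,D_2u\rangle+Nmw.$$

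Note that $J+A=j+wA$. The modulated energy, its excess, and the quantity we propagate are

$$E=\int ae,\qquad\mathcal D=E-\frac\ell2\int a\mu,\qquad\mathcal H=\max(\mathcal D,0)+N\log N.$$

We always assume that $E$ is finite at time $0$.

### Previous results

- Jerrard and Spirn [JSp] derived the Euler equation, without pinning or forcing, for $1\ll N\ll(\log\ell)^{1/2}$. They allow measures as limiting vorticities. They also allow faster growth for random vortex positions, within the restriction $N\lesssim\ell^{1/2}$ of their method.
- Serfaty [S1] treated $\ell\ll N\ll1/\varepsilon$, for Lipschitz Euler flows.
- Duerinckx and Serfaty [DS, Theorem 3] added pinning and forcing in that same range. The remark following their theorem states the full range as an open question.

I know of no later result that closes this gap. The limits in [S2, R, M] start from point-vortex ODEs rather than from (1).

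### New results

**Theorem 1.** Fix $\hat h$ and $F$, assume (2), and let $\varepsilon\to0$ with

$$1\ll N\ll1/\varepsilon,\qquad\sigma\to\sigma_0,\qquad\sigma\ell/\kappa\to\alpha,\qquad N/\kappa\to\gamma.$$

If $\sigma$ is not constant, assume also $\hat h\in L^4$. Put $a_0=\exp(\sigma_0\hat h)$. Let $v$ be a weak solution on $[0,T]$ of

$$\partial_tm+\operatorname{div}(mX_0)=0,\qquad\operatorname{div}(a_0v)=0,\qquad X_0=\alpha\nabla^\perp\hat h-F^\perp-2\gamma v, \tag{3}$$

with $v\in L^\infty_t(L^4\cap L^\infty)$, $m\in L_t^\infty(L^1\cap L^\infty)$ and $\partial_tv\in L^\infty_tL^2$.

If the solutions of (1) satisfy $\mathcal D(0)\le o(N^2)$, then $\sup_{[0,T]}\mathcal D\le o(N^2)$ and

$$j/N\to v\quad\text{in }L^\infty\big([0,T];(L^1+L^2)(\mathbb R^2)\big).$$

For well-posedness of (3) with bounded nonnegative vorticity see [D]. The main cases are:

| Regime | Vortex velocity $X_0$ | Constraint |
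|---|---|---|
| any $N$; $\kappa=N$, $\sigma=0$, $F=0$ | $-2v$ (Euler) | $\operatorname{div}v=0$ |
| $N\ll\ell$; $\kappa=N$, $\sigma=N/\ell$ | $\nabla^\perp\hat h-F^\perp-2v$ | $\operatorname{div}v=0$ |
| $N/\ell\to\gamma\in[0,\infty)$; $\kappa=\ell$, $\sigma=1$ | $\nabla^\perp\hat h-F^\perp-2\gamma v$ | $\operatorname{div}(av)=0$ |
| $N\gg\ell$; $\kappa=N$, $\sigma=1$ | $-F^\perp-2v$ | $\operatorname{div}(av)=0$ |

The last row contains [DS, Theorem 3], because for $N\gg\ell$ their hypothesis $E(0)\ll N^2$ implies ours by (7) below. Even there, we no longer need $v$ to be Lipschitz. The dissipative theorems of [DS] are not addressed here.

Theorem 1 follows from a quantitative estimate.

**Theorem 2.** Assume (2). Let $v$ and $p$ satisfy $\operatorname{div}(av)=0$ and, uniformly on $[0,T]$,

$$\|v\|_\infty+\|m\|_{L^1\cap L^\infty}\le K,\tag{4}$$

$$\begin{gathered}1+\|\nabla v\|_\infty\le\Lambda\le K',\\ \|v\|_4+\|\nabla_{t,x}v\|_{L^2\cap L^\infty}+\|\nabla_{t,x}\nabla v\|_\infty+\|p\|_2+\|\nabla_{t,x}p\|_{L^2\cap L^\infty}\le K'.\end{gathered}\tag{5}$$

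Define

$$X=\frac\ell\kappa\nabla^\perp h-F^\perp-\frac{2N}\kappa v,\qquad R=\partial_tv+mX^\perp-\nabla p.$$

There are constants $C=C(K)$, $C'=C'(K,K')$ and $N_0=N_0(K,K')$ such that, if $N_0\le N\le1/(N_0\varepsilon)$, every solution of (1) satisfies

$$\mathcal H(t)\le C\exp(C\Lambda t)\Big(\mathcal H(0)+N^2\int_0^t\|R\|_2^2+C'\varepsilon^2N^4\Big),$$

$$\|j/N-v\|_{L^1+L^2}\le C\big(\sqrt{\mathcal H}/N+\mathcal H/N^2\big).$$

For example, take the homogeneous equation and an Euler flow with smooth compactly supported vorticity. Then $R=0$ for $p=\Delta^{-1}\operatorname{div}(mX^\perp)$, and $p,\partial_tp=O(|x|^{-2})$ because $\int mv=0$. If $\mathcal D(0)\lesssim N\log N$, we obtain throughout the range

$$\sup_{[0,T]}\|j/N-v\|_{L^1+L^2}\lesssim\sqrt{\frac{\log N}N}+\varepsilon N.$$

### Method and credit

The obstacle is the trace-free stress tensor. It is bounded pointwise by the energy, of size $N\ell$, whereas Grönwall's lemma needs a bound by $\mathcal H$. We prove such a bound after averaging in time (Proposition 7).

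Up to a cost $C\mathcal H$, every vortex has degree one and is isolated at scale $\varepsilon^{1/20}$. Over a time $\varepsilon^{1/4}$, we test the vorticity equation with a quadratic polynomial centred at each such vortex. This expresses the stress in the core through the energy in a surrounding annulus and the *square* of the vortex displacement. That square is negligible.

The modulated energy and its identities come from [S1, DS]. We use the ball constructions of Jerrard [J] and Sandier [Sa], and a Jacobian estimate in the style of [JSo, ABO]. Controlling nearest-neighbour distances by a modulated energy is an idea from [S2]. Localized test functions in the vorticity equation go back to [CJ]. Section 7 is a Yudovich-type argument; compare [R] for point vortices. All the vortex estimates we need are proved below.

## 2. Conventions and rough bounds

Constants $C,c>0$ depend only on $K$, while $C'$ may also depend on $K'$. We assume $N_0\le N\le1/(N_0\varepsilon)$ with $N_0$ as large as needed. In particular $\varepsilon$ is small.

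In Sections 2 and 3, time is frozen. We assume only that $u$ is bounded, $\nabla^2u\in L^2$, $v$ satisfies (4), and $E<\infty$. Then $u$ is uniformly continuous and $|u|\to1$ at infinity. We have

$$|J|\le|Du|+|w||Du|\le|Du|+C\varepsilon e,\qquad\|\mu\|_1\le C(E+1).\tag{6}$$

Put $\|\phi\|_*=\|\phi\|_{W^{1,\infty}}+\|\nabla\phi\|_2$. Since $J\in L^2$, integration by parts with a cutoff gives

$$\int\phi\mu=N\int\phi m-\int\nabla^\perp\phi\cdot J,\qquad\Big|\int\phi\mu\Big|\le C\|\phi\|_*(N+\sqrt E+\varepsilon E).\tag{7}$$

Taking $\phi=a$ yields

$$E\le C(\mathcal D_++N\ell+\ell^2).\tag{8}$$

Let $\beta=\beta(K)>0$ be a small constant. Call the state $(u,v)$ *large* if $\mathcal H\ge\varepsilon^{-\beta}$, and *small* if $\mathcal H\le2\varepsilon^{-\beta}$.

For a large state, distinguishing $N\ge\varepsilon^{-\beta/2}$ from $N<\varepsilon^{-\beta/2}$ gives

$$N\ell+\ell^2+E\le C\mathcal H.\tag{9}$$

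For a small state, $N,\kappa,E\le M:=\varepsilon^{-2\beta}$. We write $O^*(\varepsilon^s)$ for a quantity bounded by $M^k\varepsilon^s$, with $k$ an absolute constant. This notation absorbs factors $C'$ and $\ell$. Only finitely many such bounds occur, so we can choose $\beta$ small enough that all those with $s>0$ are $o(1)$. One further condition on $\beta$ appears in Lemma 5.

**Proposition 3.** Every state satisfies:

1. $\int P\le C\mathcal H$, and hence $\|w\|_2\le C\varepsilon\sqrt{\mathcal H}$.
2. $J=J_1+J_2$, with $\|J_1\|_1\le C(N^{-2}+\varepsilon)\mathcal H$ and $\|J_2\|_2\le C\sqrt{\mathcal H}$.
3. $\big|\int a\phi\,(e-\frac\ell2\mu)\big|\le C\|\phi\|_*\mathcal H$.

For large states this follows from (6), (7) and (9). Small states are treated in the next section.

## 3. The vortices of a small state

Throughout this section the state is small. Put $e'=e-P/2$ and $s_0=\varepsilon^{1/3}$.

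**Lemma 4.** There are finitely many disjoint closed balls $B_i=\bar B(x_i,r_i)$ and integers $d_i$ such that, with

$$n=N+\sum_ir_i/s_0,\qquad\nu=2\pi\sum_id_i\delta_{x_i},$$

the following hold.

(i) $r_i\ge s_0|d_i|$, $\ \int_{B_i}e'\ge|d_i|(\frac{2\pi}3\ell-C)$, and $n\le N+CE/\ell\le M$.

(ii) $|\int\phi(\mu-\nu)|\le O^*(\varepsilon^{1/3})\|\nabla\phi\|_\infty$ for $\phi\in W^{1,\infty}$. In particular $|\sum d_i|\le CN$.

(iii) For each $x$ and almost every $r\in[s_0,1/N]$ such that $\partial B(x,r)$ misses all the $B_i$,

$$\int_{\partial B(x,r)}ae'\ge d^2\Big(\frac{\pi a(x)}r-C\Big),\qquad d=\sum_{x_i\in B(x,r)}d_i.$$

The constants $C$ do not depend on $\beta$.

*Proof.* **Degrees.** Choose a smooth $\zeta$ on $[0,\infty)$ with $\zeta(s)=1/s$ for $s\ge1/8$. Set $j'=\zeta(|u|^2)j$ and $\mu'=\operatorname{curl}j'$. Then

$$|j'-J-A|\le C|w||Du|+CNw^2\le C\varepsilon e.\tag{10}$$

Also $\mu'=\vartheta(u)\det\nabla u$, where $\vartheta(z)=2(s\zeta)'(|z|^2)$ is supported in $\{|z|<1/2\}$ and has integral $2\pi$. On $\{|u|<1/2\}$ we have $|\nabla u|^2\le2|Du|^2+CN^2\le Ce'$. Hence $|\mu'|\le Ce'$.

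For each component $U$ of $\{|u|<1/2\}$, the degree formula gives $\int_U\mu'=2\pi\deg(u,U,0)$. Call $U$ *essential* if this degree is nonzero. Each essential component has $\int_Ue'\ge c$, and the absolute degrees sum to at most $CE$.

**Circles.** Let $\Gamma$ be a circle of radius $r\ge\varepsilon$, and let $b=\min(1,\min_\Gamma|u|)$. Statements about circles are meant for almost every radius. Either $|u|\le(1+b)/2$ on all of $\Gamma$, or $|u|$ takes every value between $b$ and $(1+b)/2$. In both cases

$$\int_\Gamma\Big(\tfrac12|\nabla|u||^2+\tfrac12P\Big)\ge c(1-b)^2/\varepsilon.\tag{11}$$

In the second case we used that the integrand is at least $c\varepsilon^{-1}|w||\nabla|u||$.

Suppose $\Gamma$ misses the essential components, and let $d$ be the total degree of those it encloses. For $C_1$ large enough,

$$\int_\Gamma e'\ge\frac{\pi d^2}{r+C_1\varepsilon d^2}-CN|d|r.\tag{12}$$

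If $b<1/2$, this follows from (11). Otherwise $d$ is the winding number of $u$ on $\Gamma$. The phase then contributes at least $\pi b^2\tilde d^2/r$, where $\tilde d=d-\frac1{2\pi}\oint_\Gamma A=d+O(Nr^2)$. Add (11), minimize over $b$, and use $\tilde d^2\ge d^2-CN|d|r^2$ to get (12).

**Initial balls.** For a component $U$, choose $x\in U$ and put $\rho=\sup_{y\in U}|y-x|$. Every circle about $x$ of radius less than $\rho$ meets $U$. By (11),

$$\int_{B(x,\rho)}e'\ge c(\rho-\varepsilon)/\varepsilon.$$

Thus every component has diameter at most $C\varepsilon(1+E)$. Moreover, every essential component lies in a ball $B$ with

$$r_B\ge\varepsilon,\qquad\int_Be'\ge c\,r_B/\varepsilon.\tag{13}$$

To *merge* a family of balls means to replace two intersecting balls by a ball containing both, with the sum of their radii, and to repeat until the family is disjoint. By Vitali's lemma, choose a disjoint subfamily of the balls (13) whose triples cover them all, and merge the triples. This gives disjoint balls covering the essential components and satisfying (13) with a smaller $c$.

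**Growth.** Let $d_B$ be the total degree of the essential components in $B$. Put

$$\Phi(s)=\pi\log\big(1+s/(C_1\varepsilon)\big)-s.$$

The ratio $\Phi(s)/s$ is decreasing and at most $\pi/(C_1\varepsilon)$. So for $C_1$ large and $s$ small, our balls satisfy

$$r_B\ge s|d_B|,\qquad\int_Be'\ge r_B\Phi(s)/s.\tag{14}$$

Increase $s$ up to $s_0$. Expand concentrically the balls with $r_B=s|d_B|$, keeping this equality. Leave the others fixed, and merge at contacts. Fixed balls and mergers preserve (14). So do expansions, since (12) gives

$$\int_{\partial B}e'\ge\frac\pi{s+C_1\varepsilon}-CNd_B^2s\ge\Phi'(s).$$

At $s=s_0$ we have $\Phi(s_0)\ge\frac{2\pi}3\ell-C$. Together with (8), this proves (i).

For (ii), replace $\mu$ by $\mu'$ using (10). On each essential component $U\subset B_i$, replace $\phi$ by $\phi(x_i)$. On each other component, replace $\phi$ by its value at one point of that component. The total error is at most

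$$C\big(ns_0+\varepsilon(1+E)\big)E\,\|\nabla\phi\|_\infty.$$

The bound on $\sum d_i$ follows by taking $\phi=1$ here and in the identity (7).

Finally, (iii) follows from (12), since $\varepsilon d^2/r^2\le1$, $Nr\le1$, and $a\ge a(x)-Cr$ on the circle. ∎

A *vortex* is a centre $x_i$ with $d_i\ne0$. Note that $\sum|d_i|\le n$. Define

$$n_-=\sum_i\max(-d_i,0),\qquad\rho_i=\tfrac12\min\Big(n^{-2},\min_{k\ne i,\ d_k\ne0}|x_i-x_k|\Big),$$

$$G=\{i:\ d_i=1,\ \rho_i\ge\varepsilon^{1/20}\}.$$

**Lemma 5.** We have

$$\int P+\ell n_-+n\log n+\sum_{i\in G}\log\frac1{\rho_i}+\ell\sum_{i\notin G}|d_i|\le C\mathcal H.$$

*Proof.* **Step 1: a lower bound.** Starting from the $B_i$ at $s=s_0$, dilate all balls concentrically in proportion to $s$, merging at contacts, until $s=n^{-2}$. Call the resulting family $\mathcal B(s)$. Its total radius is at most $ns\le1/n$. A ball of $\mathcal B(s)$ containing a vortex $x_i$ contains $\bar B(x_i,s)$, because this holds initially and is preserved by dilation and merging. Put

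$$d_a=\sum_ia(x_i)d_i,\qquad\Theta=\int_{s_0}^{n^{-2}}\sum_{B\in\mathcal B(s)}(d_B^2-d_B)\frac{ds}s.$$

Every summand in $\Theta$ is nonnegative. Let $c_B$ denote the centre of $B$. By Lemma 4(iii), the integral of $ae'$ over the swept annuli is at least

$$\int_{s_0}^{n^{-2}}\sum_Bd_B^2\big(\pi a(c_B)-Cr_B\big)\frac{ds}s\ \ge\ \pi d_a\Big(\frac\ell3-2\log n\Big)+c\Theta-Cn.$$

Here we used $\sum d_B^2r_B\le n^3s$ and $|\sum a(c_B)d_B-d_a|\le Cn^2s$.

By Lemma 4(i), the balls $B_i$ themselves contribute at least $\frac{2\pi}3\ell d_a+c\ell n_--Cn$. By Lemma 4(ii),

$$E=\mathcal D+\pi\ell d_a+o(1).\tag{15}$$

Combining these facts gives

$$\int P+\ell n_-+\Theta\le C(\mathcal D_++n\log n).\tag{16}$$

**Step 2: the number of vortices.** Since $|\sum d_i|\le CN$, we have $d_a\le C(N+n_-)$. Lemma 4(i) and (15) give

$$n\le C_2(N+n_-+\mathcal D_+/\ell).$$

If $n\le2C_2N$, then $n\log n\le CN\log N$. Otherwise $n\le2C_2(n_-+\mathcal D_+/\ell)$, and $\log n\le2\beta\ell$ gives

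$$n\log n\le4C_2\beta(\ell n_-+\mathcal D_+).$$

The constants in this proof so far are independent of $\beta$. Choose $\beta$ small enough to absorb $\ell n_-$ in (16). Then

$$\int P+\ell n_-+\Theta+n\log n\le C\mathcal H.$$

**Step 3: isolation.** Let $k(s)$ count the indices with $d_i=1$ and $2\rho_i\ge s$. A ball of $\mathcal B(s)$ with degree one and no negative vortex contains exactly one vortex, and that vortex is counted by $k(s)$. For every integer $d$ we have $\mathbf 1_{d=1}\ge d-(d^2-d)$. Therefore

$$\sum_i|d_i|-k(s)\le3n_-+\sum_{B\in\mathcal B(s)}(d_B^2-d_B).$$

Integrate against $ds/s$ over $[s_0,n^{-2}]$. The right side gives at most $\ell n_-+\Theta\le C\mathcal H$. On the left, each $i\in G$ contributes $\log(n^{-2}/(2\rho_i))$. Each $i\notin G$ contributes at least

$$|d_i|\log\big(n^{-2}/(2\varepsilon^{1/20})\big)\ge|d_i|\ell/40.$$

Since $n\log n\le C\mathcal H$, the lemma follows. ∎

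We will need to use the discs found at one time at slightly later times. Call a finite family of disjoint discs $\Omega_i=B(z_i,\rho_i)$ *adapted* to the state if:

- $\varepsilon^{1/20}\le\rho_i\le N^{-2}$;
- each $z_i$ is within $\varepsilon^{1/10}$ of a vortex;
- $\sum_i\log(n/\rho_i)\le C\mathcal H$ and $E\le\pi\ell\sum_ia(z_i)+C\mathcal H$.

By Lemma 5 and (15), the family $\{B(x_i,\rho_i)\}_{i\in G}$ is adapted. To any adapted family associate the weight

$$\omega(x)=|x-z_i|/\rho_i\ \text{ on }\Omega_i,\qquad\omega=1\ \text{ elsewhere}.$$

**Lemma 6.** (a) If $z$ is within $\varepsilon^{1/10}$ of a vortex and $2\varepsilon^{1/10}\le\rho\le N^{-2}$, then

$$\int_{B(z,\rho)}ae\ge\pi\ell a(z)-C\log(n/\rho).$$

(b) For an adapted family, $\int\omega e\le C\mathcal H$.

*Proof.* (a) Let $x_k$ be the nearby vortex. All the $B_i$ have radius at most $ns_0\le\rho/8$. If another vortex lies within $\rho/4$ of $x_k$, both of their balls lie in $B(z,\rho)$. The integral is then at least

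$$(a(z)-C\rho)\big(\tfrac{4\pi}3\ell-C\big)\ge\pi\ell a(z).$$

Otherwise, consider the circles about $x_k$ with radii in $[s_0,\rho/4]$. Apart from a set of radii of measure at most $2ns_0$, they miss all the $B_i$ and enclose degree $d_k\ne0$. By Lemma 4(iii), they contribute at least

$$\pi a(x_k)\log\frac\rho{12ns_0}-C.$$

Add the contribution of $B_k$, and use $\ell|a(x_k)-a(z)|\le1$.

(b) For $2\varepsilon^{1/20}\le\theta\le1$, apply (a) to the discs $B(z_i,\theta\rho_i)$. There are at most $C\mathcal H$ of them. Subtracting their energies from $E$ gives

$$\int_{\{\omega\ge\theta\}}e\le C\mathcal H\big(1+\log(1/\theta)\big).$$

This also holds for smaller $\theta$, because adaptedness gives $E\le C\ell\mathcal H$. Integrate over $\theta\in(0,1)$. ∎

*Proof of Proposition 3 for small states.* Item 1 is contained in Lemma 5. For the other items, use the adapted family indexed by $G$.

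Outside its discs, $Du$ has $L^2$ norm at most $C\sqrt{\mathcal H}$. Inside them, Cauchy–Schwarz gives

$$\int_{\bigcup\Omega_i}|Du|\le C\Big(\int\omega e\Big)^{1/2}\Big(\sum_i\rho_i^2\Big)^{1/2}\le C\sqrt{\mathcal H}\,N^{-3/2}\le C\mathcal HN^{-2}.$$

Since $\varepsilon E\le N^{-2}$, item 2 follows from (6).

For item 3, put $\eta_i=\int_{\Omega_i}ae-\pi\ell a(x_i)$. Lemma 6(a) gives $\eta_i\ge-C\log(n/\rho_i)$, and adaptedness gives $\sum\eta_i\le C\mathcal H$. Hence $\sum|\eta_i|\le C\mathcal H$. With Lemma 6(b), this yields

$$\int a\phi e=\pi\ell\sum_{i\in G}(a\phi)(x_i)+O(\|\phi\|_*\mathcal H).$$

By Lemmas 4(ii) and 5, $\frac\ell2\int a\phi\mu$ has the same expansion. ∎

## 4. Evolution identities

In Sections 4–6 we assume the hypotheses of Theorem 2. The difference $u(t)-u(0)$ is bounded in $H^2$ and Lipschitz into $L^2$. With (5), this gives

$$Du,w\in L^\infty_tH^1,\qquad\partial_tDu\in L^\infty_tH^{-1},\qquad\partial_tw\in L^\infty_tL^2.$$

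These facts justify the computations below and show that $E$ and $\mathcal D$ are absolutely continuous. Define

$$W=2A+\kappa F^\perp=\ell\nabla^\perp h-\kappa X,\qquad q=f-|A|^2-\kappa F^\perp\cdot A,$$

$$V=\langle i\partial_tu,Du\rangle,\qquad S_{kl}=\langle D_ku,D_lu\rangle-\tfrac12\delta_{kl}|Du|^2.$$

The tensor $S$ is symmetric and trace-free, with $|S|\le Ce$. Since $\operatorname{div}(aA)=0$, equation (1) reads

$$i\kappa\partial_tu=a^{-1}D\cdot(aDu)+a\varepsilon^{-2}wu+iW\cdot Du+qu.$$

Pairing it with $iu$, with $Du$, and with $a\partial_tu$ gives respectively

$$\operatorname{div}(aJ)=-\tfrac a2(\kappa\partial_tw-W\cdot\nabla w),\tag{17}$$

$$\kappa V=a^{-1}\operatorname{div}(aS)-\nabla P+e\nabla h+NmJ^\perp+\tfrac12(\mu-Nmw)W^\perp-\tfrac12q\nabla w,\tag{18}$$

$$\frac{dE}{dt}=-\int a\big(W\cdot V+\tfrac12q\,\partial_tw+J\cdot\partial_tA\big).\tag{19}$$

For (18) we used $[D_1,D_2]=-iNm$, which gives $\langle D\cdot Du,Du\rangle=\operatorname{div}S+NmJ^\perp$. We also used $\langle iW\cdot Du,Du\rangle=\langle iD_1u,D_2u\rangle W^\perp$.

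Direct differentiation gives $\partial_t(J+A)=\nabla\langle iu,\partial_tu\rangle+2V+w\partial_tA$. Thus

$$\partial_t\mu=\operatorname{curl}(2V+w\partial_tA).\tag{20}$$

**The excess.** By (19) and (20),

$$\frac{d\mathcal D}{dt}=\int a\Big(\kappa X\cdot V-\tfrac12q\,\partial_tw-J\cdot\partial_tA+\tfrac\ell2w\nabla^\perp h\cdot\partial_tA\Big).$$

Insert (18), and use

$$X\cdot W^\perp=-\ell X\cdot\nabla h,\qquad\partial_tA+NmX^\perp=N(\nabla p+R).$$

Integrating the pressure term by parts with (17), we obtain

$$\begin{aligned}\frac d{dt}\Big(\mathcal D+\int gw\Big)={}&-\int aS:\nabla X+\int P\operatorname{div}(aX)+\int a(X\cdot\nabla h)\big(e-\tfrac\ell2\mu\big)\\&-N\int aJ\cdot R+\int g_1w,\end{aligned}\tag{21}$$

where

$$g=\tfrac a2(q+N\kappa p),\qquad g_1=\partial_tg+\tfrac12\operatorname{div}(aqX-NapW)+\tfrac\ell2a\big(NmX\cdot\nabla h+\nabla^\perp h\cdot\partial_tA\big).$$

By (2), (4) and (5),

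$$\|g\|_2+\|g_1\|_2\le C'\kappa^2,\qquad\|R\|_{L^2\cap L^\infty}\le C',\qquad\|X\|_{W^{1,\infty}}+\|X\cdot\nabla h\|_*\le C\Lambda.\tag{22}$$

**The vorticity.** Inserting (18) into (20) and discarding gradients gives

$$\kappa\partial_t\mu=\operatorname{curl}\big(2\operatorname{div}S+\mu W^\perp+Z\big),\tag{23}$$

$$Z=2S\nabla h+2e\nabla h+2NmJ^\perp+w\big(\nabla q-NmW^\perp+\kappa\partial_tA\big).$$

Here $\|W\|_{W^{2,\infty}}\le C'\kappa$. For a small state, (6) and Young's inequality give

$$|Z|\le Ce+Z_0,\qquad\|Z_0\|_1\le CN^2+C'\varepsilon^2\kappa^4\le CN^2.\tag{24}$$

## 5. The time-averaged stress estimate

**Proposition 7.** For every $t\le T$,

$$\Big|\int_0^t\!\!\int aS:\nabla X\Big|\le C\Lambda\int_0^t\mathcal H+1.$$

*Proof.* Put $\Pi=a\nabla X$. Then $|\Pi|\le C\Lambda$, and $\Pi$ is $C'$-Lipschitz in space and time. Divide $[0,t]$ into intervals of length $\tau=\varepsilon^{1/4}$ and at most one shorter interval. Let $I=[t_0,t_1]$ be one of them.

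**Step 1: reduction to small states.** On any subinterval of $I$ where the state is small, (21) shows that $\mathcal D$ oscillates by $O^*(\tau)=o(1)$. By continuity, the state is either large throughout $I$ or small throughout $I$.

In the large case, (9) bounds the contribution of $I$ by $C\Lambda\int_I\mathcal H$. In the small case, the shorter interval contributes $O^*(\tau)\le1$. So assume that $|I|=\tau$ and that the state is small on $I$.

Let $\nu_s$ be the measure of Lemma 4 at time $s\in I$. By (23), (24) and Lemma 4(ii),

$$\Big|\int\psi(\mu_s-\nu_{t_0})\Big|+\Big|\int\psi(\nu_s-\nu_{t_0})\Big|\le O^*(\varepsilon^{1/4})\|\psi\|_{W^{2,\infty}}.\tag{25}$$

Taking $\psi=a$ shows that $E$, like $\mathcal D$ and $\mathcal H$, oscillates by $o(1)$ on $I$. In particular, the values of $\mathcal H$ on $I$ are comparable.

**Step 2: following the isolated vortices.** From now on, $x_i,\rho_i,G$ refer to time $t_0$, and $\Omega_i=B(x_i,\rho_i)$. Fix $\chi\in C_c^\infty(B(0,1);[0,1])$ equal to $1$ on $B(0,1/2)$. Write $\chi_{i,r}=\chi((\cdot-x_i)/r)$.

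For $i\in G$, apply (25) to $\chi_{i,\varepsilon^{1/10}}$. Its integral against $\nu_{t_0}$ is $2\pi$, and the error is $O^*(\varepsilon^{1/20})$. So at every time in $I$ there is a vortex within $\varepsilon^{1/10}$ of $x_i$.

Let $G'$ consist of those $i\in G$ for which $\Omega_i$ contains no negative vortex at time $t_1$. The discs are disjoint, so Lemma 5 gives

$$\ell\,\#(G\setminus G')\le\ell\,n_-(t_1)\le C\mathcal H.$$

It follows that the family $\{\Omega_i\}_{i\in G'}$ is adapted at every $s\in I$. Indeed,

$$E(s)\le E(t_0)+1\le\pi\ell\sum_{i\in G'}a(x_i)+C\mathcal H.$$

The logarithmic condition follows from Lemma 5 and

$$n(t_0)\log n(s)\le n(t_0)\log n(t_0)+n(s)\log n(s).$$

Let $\omega$ be the weight of this family. It is independent of $s$, and Lemma 6 gives

$$\int\omega\,e(s)\le C\mathcal H(s)\qquad(s\in I).\tag{26}$$

For $i\in G'$, (25) gives $\int\chi_{i,\rho_i}\nu_{t_1}=2\pi+o(1)$. All vortices in $\Omega_i$ at time $t_1$ are positive. Hence $B(x_i,\rho_i/2)$ contains exactly one, say $y_i$. It has degree one, and $|y_i-x_i|\le\varepsilon^{1/10}$.

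Now apply (25) to the components of $(x-x_i)\chi_{i,\rho_i/2}$. Their $W^{2,\infty}$ norms are at most $C\varepsilon^{-1/20}$, so

$$|y_i-x_i|=O^*(\varepsilon^{1/5}).\tag{27}$$

**Step 3: a quadratic test function.** For $i\in G'$, let $\Pi_i$ be the symmetric trace-free part of $\Pi(t_0,x_i)$. The linear field $\Pi_i(x-x_i)$ is divergence-free. It therefore equals $\nabla^\perp Q_i$, for a homogeneous quadratic polynomial $Q_i$ in $x-x_i$. Set

$$\psi=\sum_{i\in G'}Q_i\,\chi_{i,\rho_i/2},\qquad Y=\nabla^\perp\psi.$$

The supports are disjoint, so

$$|Y|\le C\Lambda N^{-2}\omega,\qquad|\nabla Y|\le C\Lambda,\qquad\|Y\|_{W^{2,\infty}}\le C\Lambda\varepsilon^{-1/20}.$$

On $B(x_i,\rho_i/4)$ we have $S:\nabla Y=S:\Pi(t_0,x_i)$. Outside these discs, $\omega\ge1/4$. Thus, on $I\times\mathbb R^2$,

$$|S:(\Pi-\nabla Y)|\le(C\Lambda+C'N^{-2})\,\omega e+C'\tau e.$$

For $N_0$ large, (26) gives

$$\int_I\!\int|S:(\Pi-\nabla Y)|\le C\Lambda\int_I\mathcal H.\tag{28}$$

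Testing (23) with $\psi$ gives

$$2\int_I\!\int S:\nabla Y=\kappa\int\psi(\mu_{t_1}-\mu_{t_0})+\int_I\!\int(Y\cdot W^\perp)\mu+\int_I\!\int Y\cdot Z.\tag{29}$$

We estimate the three terms on the right.

- We have $\int\psi\nu_{t_0}=0$. By (27), $\int\psi\nu_{t_1}=2\pi\sum Q_i(y_i)=O^*(\varepsilon^{2/5})$. By Lemma 4(ii), the first term is therefore $O^*(\varepsilon^{1/3})=o(\tau)$.
- For each $s$, the function $Y\cdot W^\perp(s)$ vanishes on the support of $\nu_{t_0}$. By (25), its integral against $\mu_s$ is $O^*(\varepsilon^{1/5})$. The second term is thus $o(\tau)$.
- By (24) and (26), $\int|Y||Z|\le C\Lambda N^{-2}(\mathcal H+N^2)\le C\Lambda\mathcal H$.

Since $\mathcal H\ge1$, (28) and (29) yield

$$\Big|\int_I\!\int S:\Pi\Big|\le C\Lambda\int_I\mathcal H.$$

Summing over the intervals proves the proposition. ∎

## 6. Proof of Theorem 2

Integrate (21) in time. Proposition 7 controls the first term on the right. By Proposition 3 and (22), the second and third terms are at most $C\Lambda\mathcal H$. For $N_0$ large, the same estimates give

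$$N\Big|\int aJ\cdot R\Big|\le CN\sqrt{\mathcal H}\,\|R\|_2+C'(N^{-1}+\varepsilon N)\mathcal H\le C\mathcal H+N^2\|R\|_2^2.$$

Since $\kappa\le K(N+\ell)$, we also have

$$\Big|\int gw\Big|+\Big|\int g_1w\Big|\le C'\varepsilon\kappa^2\sqrt{\mathcal H}\le\tfrac14\mathcal H+C'\varepsilon^2N^4+1.$$

Take the positive part of the resulting bound for $\mathcal D(t)$, add $N\log N$, and absorb $\frac14\mathcal H(t)$. This gives

$$\mathcal H(t)\le C\mathcal H(0)+CN^2\int_0^t\|R\|_2^2+C'(1+t)\varepsilon^2N^4+C\Lambda\int_0^t\mathcal H.$$

Grönwall's lemma gives the first estimate of the theorem. The second follows from $j-Nv=J-Nwv$ and Proposition 3. ∎

## 7. Proof of Theorem 1

**Changing the reference field.** Write $\mathcal D[v]$ and $\mathcal H[v]$ to show the reference field. Suppose $v$ and $v+\xi$ both satisfy (4), with $\xi\in L^2$. Expanding the definitions gives

$$\mathcal D[v+\xi]-\mathcal D[v]=-N\int aJ\cdot\xi+\frac{N^2}2\int a(1-w)|\xi|^2+\frac{\ell N}2\int w\,\nabla^\perp a\cdot\xi.$$

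Proposition 3 needs neither smoothness of $v$ nor a divergence constraint. Together with $\|\xi\|_\infty\le2K$ and $\varepsilon N\le1$, it yields

$$\mathcal H[v+\xi]\le C\big(\mathcal H[v]+N^2\|\xi\|_2^2\big).\tag{30}$$

**Mollification.** Let $v$ be the solution of (3). A subscript $\eta\in(0,1/2)$ denotes spatial mollification at scale $\eta$. Constants $C$ may now depend on the norms of $v$, but not on $\eta$ or $\varepsilon$. Terms $o(1)$ tend to zero as $\varepsilon\to0$ with $\eta$ fixed.

Both $\operatorname{curl}v$ and $\operatorname{div}v=-\sigma_0\nabla\hat h\cdot v$ are bounded in $L^2\cap L^\infty$. The Calderón–Zygmund inequality gives $\|\nabla v\|_r\le Cr$ for $2\le r<\infty$. Hence, uniformly in time,

$$\|v\|_{C^{1/2}}\le C,\qquad\|v_\eta-v\|_2\le C\eta,\qquad\|\nabla v_\eta\|_\infty\le C|\log\eta|.$$

**Restoring the constraint.** By Lax–Milgram, there is a unique curl-free $\xi\in L^2$ with

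$$\operatorname{div}(a\xi)=-\operatorname{div}\big(av_\eta-(a_0v)_\eta\big).$$

Then $\tilde v=v_\eta+\xi$ satisfies $\operatorname{div}(a\tilde v)=0$ and $\operatorname{curl}\tilde v=m_\eta$. The energy estimate gives

$$\|\xi\|_2\le C\|a-a_0\|_4\|v\|_4+C\eta\|\nabla a_0\|_2\|v\|_\infty\le C\eta+o(1),$$

$$\|\partial_t\xi\|_2\le C\big(\|a-a_0\|_\infty+\eta\big)\|\partial_tv\|_2\le C\eta+o(1).$$

Writing $\xi=\nabla\phi$, we have

$$\Delta\phi+\nabla h\cdot\nabla\phi=(\sigma_0\nabla\hat h\cdot v)_\eta-\nabla h\cdot v_\eta.$$

The right side is uniformly bounded in $L^2\cap C^{1/2}$. The $L^2$ estimate for the Laplacian and interior Schauder estimates on unit balls give

$$\|\nabla\xi\|_2+\|\xi\|_{W^{1,\infty}}\le C.$$

Differentiating the equation once in space or time and applying Schauder estimates again gives

$$\|\xi\|_{W^{2,\infty}}+\|\partial_t\xi\|_{W^{1,\infty}}\le C_\eta.$$

**The residual.** By (3), the field $(\partial_tv+mX_0^\perp)_\eta$ is curl-free and lies in $L^2([0,T]\times\mathbb R^2)$. Gradients of test functions are dense in the space of such fields. Choose $p\in C_c^\infty(\mathbb R\times\mathbb R^2)$, independent of $\varepsilon$, whose gradient approximates it within $\eta$ in that norm.

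The pair $(\tilde v,p)$ satisfies the hypotheses of Theorem 2, with $K$ independent of $\eta$, $\Lambda=C|\log\eta|$, and $K'=K'(\eta)$. With $X$ computed from $\tilde v$, its residual is

$$R=\big[(\partial_tv+mX_0^\perp)_\eta-\nabla p\big]+\partial_t\xi+\big[m_\eta X_0^\perp-(mX_0^\perp)_\eta\big]+m_\eta(X-X_0)^\perp.$$

The third term has $L^2$ norm at most $C\eta^{1/2}$, since $X_0\in C^{1/2}$. The fourth has $L^2$ norm at most $C\|\tilde v-v\|_2+o(1)$. Thus

$$\sup_{[0,T]}\|\tilde v-v\|_2^2+\int_0^T\|R\|_2^2\le C\eta+o(1).$$

**Conclusion.** Suppose $\mathcal H[v](t_0)=o(N^2)$. This holds for $t_0=0$. Use (30) to pass from $v$ to $\tilde v$, apply Theorem 2 from time $t_0$, and use (30) to return to $v$. Since $\varepsilon N\to0$, for every $T_0>0$ we get

$$\limsup_{\varepsilon\to0}\ \sup_{t_0\le t\le\min(T,\,t_0+T_0)}\frac{\mathcal H[v](t)}{N^2}\le C\eta^{1-C_*T_0}.$$

The constants $C$ and $C_*$ do not depend on $\eta$ or $t_0$. Choose $T_0=1/(2C_*)$ and let $\eta\to0$. The left side must vanish.

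Finitely many repetitions give $\sup_{[0,T]}\mathcal H[v]=o(N^2)$. The convergence of $j/N$ now follows from $j-Nv=J-Nwv$ and Proposition 3. ∎
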